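\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem{eg}{Example}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}

\begin{document}
\title{Achieving the Tension Bound:\\ Oblivious Transfer from an Arbitrary Correlation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every non-trivial pair of correlated random variables lets two honest-but-curious parties carry out oblivious transfer (OT). This paper studies how many samples of the pair are required.

The number of samples needed for one OT is determined for every distribution, up to an absolute constant factor. It is $\Theta(1/\delta)$, where $\delta$ is the squared Hellinger distance to the nearest trivial distribution. The constants depend neither on the alphabets nor on the probabilities, and $\delta$ has a closed form up to a constant factor.

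The rate at which independent OTs can be produced is shown to match the tension upperbound of Prabhakaran and Prabhakaran within a factor $O(\log k)$, where $k$ is the size of the smaller alphabet. In particular, whenever one party's sample is a bit, tension gives the rate up to an absolute constant. A quantitative completeness theorem for two-party functionalities on arbitrarily large domains also follows.
\end{abstract}

\section{Introduction}

Two parties who can only exchange messages can compute very little with information theoretic security. The situation changes if they are given a \emph{set up}: independent samples of a pair $(X,Y)\sim P$, with Alice receiving $X$ and Bob receiving $Y$. A set up is useless if $X$ and $Y$ are independent given a variable known to both parties. Every other set up yields oblivious transfer (OT)~\cite{Kilian00,CMW04,MPR12}, and hence general secure computation~\cite{GMW87}. It even does so at a positive rate~\cite{IKOS09,IKOPSW11}. The central quantitative question is how much a given set up is worth. How many samples does one OT cost, and at what rate can many be produced?

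Impossibility results come from quantities that no protocol can increase. Wolf and Wullschleger~\cite{WW08} found three such quantities. Prabhakaran and Prabhakaran~\cite{PP14} unified and strengthened them through the \emph{region of tension}. Their bound implies that the rate $R(P)$ of producing independent OTs is $O(\tau(P))$, where
\begin{equation}\label{eq:tau}
\tau(P)=\min_{p_{Q|XY}}\; I(Y;Q|X)+I(X;Q|Y)+I(X;Y|Q).
\end{equation}
They asked whether the tension bound can be loose, and whether tension can be based on quantities other than mutual information.

The general protocols in the literature do not meet this bound. They isolate two of Alice's symbols, or a $2\times2$ submatrix of $P$, and their efficiency depends on the probabilities found there. For large alphabets, to our knowledge, it was open whether a set up that is far from every useless one gives even one OT from a bounded number of samples.

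More is known about the capacity for a single transfer of long strings~\cite{NW08,AC13,RP14,SW25}. Koyama and Watanabe~\cite{KW26} recently obtained the rate $H_2(2p(1-p))-H_2(p)$ for the binary symmetric channel, where $H_2$ is the binary entropy function. But a string OT hides only one choice bit, and so it gives only one independent OT however long its strings are~\cite{WW08}. These results therefore do not bound $R(P)$ from below.

We give protocols for all set ups. Let $N(P)$ be the number of samples needed for one OT with a small constant error, and let $\delta(P)$ be the squared Hellinger distance from $P$ to the nearest useless distribution. Our first result (Theorem~\ref{thm:samples}) is
\begin{equation}\label{eq:main1}
N(P)=\Theta\big(1/\delta(P)\big),
\end{equation}
with absolute constants. Thus OT becomes possible as soon as there are enough samples to tell $P$ apart from each useless distribution. Our second result (Theorem~\ref{thm:rate}) is
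\begin{equation}\label{eq:main2}
\Omega\!\left(\frac{\tau(P)}{\log k}\right)\le R(P)\le O(\tau(P)),
\qquad k=\min\{|\sX|,|\sY|\}.
\end{equation}
We do not know whether the factor $\log k$ can be removed. As in~\cite{PP14}, the parties are honest-but-curious, and communication and local computation are free.

The difficulty in~\eqref{eq:main1} is that the likelihood ratio $P(x,y)/P(x)P(y)$ may range over arbitrarily many scales, with neither party knowing the scale of the sample at hand. We have Bob hide his sample in a Poisson list of decoys. A fixed point theorem lets us choose their intensities so that Alice's chance of decoding wrongly is the same for every value of his sample. This makes any set up with large enough $\delta$ look, to Bob, like one fixed binary symmetric channel.

For~\eqref{eq:main2} we construct a variable $Q$ in~\eqref{eq:tau} and a protocol together. Each pair $(x,y)$ that contributes much to the tension of $Q$ is shown to yield a proportional number of OTs.

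\paragraph*{Outline} Section~\ref{sec:tension} gives the definitions and a formula that approximates $\delta$. Section~\ref{sec:samples} proves~\eqref{eq:main1} and applies it to functionalities with inputs. Section~\ref{sec:rate} proves~\eqref{eq:main2}. The appendix contains a known construction for removing errors, in the form that we need.

\section{Tension and Its Hellinger Counterpart}\label{sec:tension}

\subsection{Definitions}

A set up is a p.m.f.\ $P$ on a finite set $\sX\times\sY$, in which every symbol has positive marginal probability. We write $W_x$ for the law of $Y$ given $X=x$. Logarithms are to base 2, and $\log^+z=\log\max\{1,z\}$. All implied constants are absolute unless stated otherwise.

An \emph{OT} is a sample in which Alice gets bits $(u,s)$ and Bob gets bits $(v,t)$, uniform subject to $s\oplus t=uv$. This is the usual random bit-OT after relabelling, and it is symmetric in the two parties~\cite{WW06}.

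We use the security definition of~\cite{PP14}. A protocol \emph{$\epsilon$-securely samples} $(U,V)$ if the following hold in total variation distance. Its outputs are within $\epsilon$ of $(U,V)$. The pair formed by Alice's view and Bob's output is within $\epsilon$ of $(\Sigma,V)$, for some $\Sigma$ such that $\Sigma-U-V$ is a Markov chain. The symmetric condition holds for Bob.

Let $N(P)$ be the least $n$ such that one OT can be $\frac1{40}$-securely sampled from $n$ samples of $P$. Let $R(P)$ be the limit, as $\epsilon\downarrow0$, of the supremum of $m/n$ over protocols that $\epsilon$-securely sample $m$ independent OTs from $n$ samples.

A pair is \emph{resolvable} if its two members are independent given some $Q$ that is a function of each of them. Equivalently, its law has the form
\begin{equation}\label{eq:blocks}
T=\sum_i\pi_i\,\mu_i\times\nu_i,
\end{equation}
where the $\mu_i$ have disjoint supports and so do the $\nu_i$. If the parties' views are resolvable, they remain so after communication and local computation: append the transcript to $Q$.

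The region of tension $\mathfrak T(X;Y)$ is the upward closure of the set of triples $(I(Y;Q|X),I(X;Q|Y),I(X;Y|Q))$. We use two results of~\cite{PP14}. The region is closed, and it contains the origin only for resolvable pairs. If $(U,V)$ can be sampled from $(X,Y)$ at rate $r>0$, then $\mathfrak T(X;Y)\subseteq r\cdot\mathfrak T(U;V)$. Since an OT is not resolvable, these give
\begin{equation}\label{eq:PP}
R(P)\le\tau(P)/\tau(\mathrm{OT})=O(\tau(P)).
\end{equation}

\begin{definition}
Let $X'$ be a copy of $X$ that is conditionally independent of $X$ given $Y$. Define
\[
\delta(P)=\min_{T\text{ resolvable}}\tfrac12\big\|\sqrt P-\sqrt T\big\|^2,
\qquad
\eta(P)=1-\E\sum_y\sqrt{W_X(y)W_{X'}(y)},
\]
where $\|\cdot\|$ is the Euclidean norm. We call $\eta(P)$ the \emph{Hellinger tension} of $P$.
\end{definition}

The minimum exists because the resolvable laws on $\sX\times\sY$ form a compact set. Recall that the total variation distance between $P$ and $T$ is at most $\|\sqrt P-\sqrt T\|$. Directly from the definition,
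\begin{equation}\label{eq:tensor}
1-\eta(P^n)=(1-\eta(P))^n.
\end{equation}

\subsection{Distance from Resolvability}

\begin{lemma}\label{lem:round}
$\delta(P)\le128\,\eta(P)$.
\end{lemma}
\begin{IEEEproof}
Consider the unit vectors $f_x=\sqrt{W_x}$, and put
\[
g_y=\E[f_X\mid Y=y],\qquad d(x)=\sum_yW_x(y)\|f_x-g_y\|^2.
\]
Then $\E\,d(X)=1-\E\|g_Y\|^2=\eta$. Call $x$ \emph{good} if $d(x)\le1/128$. If no symbol is good, then $\eta>1/128$ and there is nothing to prove.

For any $x,x'$, the triangle inequality through each $g_y$ gives
\[
\|f_x-f_{x'}\|^2\sum_y\min\{W_x(y),W_{x'}(y)\}\le2(d(x)+d(x')).
\]
The sum on the left is at least $1-\|f_x-f_{x'}\|$. Hence
\begin{equation}\label{eq:gap}
\|f_x-f_{x'}\|\le\tfrac12\quad\Longrightarrow\quad\|f_x-f_{x'}\|^2\le4(d(x)+d(x')).
\end{equation}
So two good symbols at distance at most $\frac12$ are at distance at most $\frac14$. Being at distance at most $\frac12$ is therefore an equivalence relation on the good symbols.

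For a class $i$, let $\sY_i$ be the set of $y$ with $\|g_y-f_x\|\le\frac14$ for some $x$ in that class. These sets are disjoint. Let $x_i$ minimize $d$ over the class. By Markov's inequality, $W_{x_i}(\sY_i)\ge1-16d(x_i)>0$. Let $\nu_i$ be $W_{x_i}$ conditioned on $\sY_i$. Then
\[
\|f_{x_i}-\sqrt{\nu_i}\|^2=2-2\sqrt{W_{x_i}(\sY_i)}\le32d(x_i).
\]
With~\eqref{eq:gap}, this gives $\|f_x-\sqrt{\nu_i}\|^2\le80d(x)$ for every $x$ in the class.

Assign each remaining $x$ to an arbitrary class $i$. For these symbols, $\|f_x-\sqrt{\nu_i}\|^2\le2\le256d(x)$. Writing $i(x)$ for the class of $x$, the law $T(x,y)=P(x)\nu_{i(x)}(y)$ is resolvable, and $\|\sqrt P-\sqrt T\|^2\le256\eta$.
\end{IEEEproof}

The reverse inequality $\eta=O(\delta)$ will follow from Theorem~\ref{thm:samples}.

\subsection{A Few Examples}

\begin{eg}\label{eg:bss}
Let $X$ be a uniform bit. If $Y$ is obtained by erasing $X$ with probability $p$, then $\eta=p(1-p)/2$. If $Y$ is obtained by flipping $X$ with probability $p$ (the binary symmetric source), then $\eta=2p(1-p)\big(1-2\sqrt{p(1-p)}\big)$.
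\end{eg}

\begin{eg}
Let $(X,Y)$ be a uniform edge of a $D$-regular bipartite graph with no 4-cycle, where $D\ge2$. Every $2\times2$ submatrix of $P$ contains at most three edges, so its probability vanishes as the graph grows. Yet $\eta=(1-1/D)^2\ge\frac14$. By the next theorem, a fixed number of samples suffices for all such graphs.
\end{eg}

\section{The Number of Samples Needed for Oblivious Transfer}\label{sec:samples}

\begin{theorem}\label{thm:samples}
For every set up $P$ that is not resolvable,
\[
N(P)=\Theta(1/\delta(P))=\Theta(1/\eta(P)).
\]
Moreover, for $m\ge1$ and $0<\epsilon<1$, the parties can $\epsilon$-securely sample $m$ OTs from $O\big((m+\log(1/\epsilon))/\eta(P)\big)$ samples, in a constant number of rounds. In particular, $R(P)=\Omega(\delta(P))$.
\end{theorem}

\subsection{The Converse}

The following is a quantitative form of the familiar impossibility of OT without a set up.

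\begin{lemma}\label{lem:imposs}
Suppose a protocol $\epsilon$-securely samples an OT, and its final views are within total variation distance $\epsilon'$ of a resolvable pair. Then $\epsilon+\epsilon'\ge\frac1{20}$.
\end{lemma}
\begin{IEEEproof}
Put $\gamma=\epsilon+\epsilon'$, and apply the output functions to the resolvable pair. Given $Q$, draw further independent copies $(u',s')$ and $(v',t')$ of the two outputs. Each of the four pairs of outputs violates the OT relation with probability at most $\gamma$. Adding the four relations gives $(u\oplus u')(v\oplus v')=0$. Thus $\E[pp']\le4\gamma$, where $p=\Pr[u\ne u'|Q]$ and $p'=\Pr[v\ne v'|Q]$.

Bob can sample $u'$ by himself, so security gives $\E p\ge\frac12-\gamma$. Likewise $\E p'\ge\frac12-\gamma$. Since $p,p'\le\frac12$, we have $pp'\ge(p+p')/2-\frac14$. Hence $4\gamma\ge\frac14-\gamma$.
\end{IEEEproof}

Let $T$ attain $\delta=\delta(P)$. Then $\frac12\|\sqrt{P^n}-\sqrt{T^n}\|^2=1-(1-\delta)^n\le n\delta$. Running a protocol on $T^n$ instead of $P^n$ makes its views resolvable, and moves them by at most $\sqrt{2n\delta}$. (We may define its messages arbitrarily on impossible views, and bound its number of rounds at an arbitrarily small cost in error.) Lemma~\ref{lem:imposs} now gives
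\begin{equation}\label{eq:converse}
N(P)\ge\frac1{3200\,\delta(P)}.
\end{equation}

\subsection{Faulty Batches}

Our protocols first produce OTs that fail with a small constant probability.

\begin{definition}
Suppose Alice outputs $u,s\in\{0,1\}^\ell$ and Bob outputs $v,t\in\{0,1\}^\ell$. This is an \emph{$\epsilon$-faulty batch of size $\ell$} if two conditions hold. First, there is an event of probability at least $1-\epsilon$, possibly involving extra randomness, such that given this event and Alice's view, $v$ is uniform and $s\oplus t=u\wedge v$. Second, the same is true, with a possibly different event, for Bob's view and $u$.
\end{definition}

Suppose that, given a party's view, each of the $2^\ell$ compatible outputs of the other party has probability at least $2^{-\ell}\psi$, where $\psi\ge0$ depends on the view. Then such an event exists with probability $\E\psi$. In particular, for $\ell=1$ the failure probability for a party can be taken to be at most
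\begin{equation}\label{eq:bias}
\E|\text{bias}|+2\Pr[s\oplus t\ne uv].
\end{equation}
Here the bias is $\Pr[0]-\Pr[1]$ for the other party's first bit, given the view.

\begin{lemma}\label{lem:combine}
Let $\epsilon_0=1/2200$. From $O(m+\log(1/\epsilon))$ independent $\epsilon_0$-faulty batches of size $\ell$, the parties can $\epsilon$-securely sample $\ell m$ OTs in a constant number of rounds.
\end{lemma}

This is essentially the constant-rate error-tolerant combiner of Harnik, Ishai, Kushilevitz and Nielsen~\cite{HIKN08}; see also~\cite{IKOS09}. A proof is given in the appendix.

\subsection{Emulating a Binary Symmetric Channel}

The next lemma is the main step. Poisson codebooks are a known tool in one-shot coding~\cite{LA21}, and independent copies of the noise are used for string OT in~\cite{KW26}. What we add is a choice of intensities under which Bob learns almost nothing about whether Alice has erred.

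\begin{lemma}\label{lem:bsc}
Let $0<\alpha<\frac12$ and $\beta=1-\eta(P)$. Using one sample of $P$ and one message from Bob, Alice and Bob can output bits $A$ and $B$ with the following properties.
\begin{enumerate}
\item $\Pr[A\ne B]=\alpha$.
\item If $\theta=\Pr[A\ne B\mid\text{Alice's view}]$, then $\E[\theta(1-\theta)]=\alpha/2$.
\item If $\hat\alpha=\Pr[A\ne B\mid\text{Bob's view}]$, then $\E|\hat\alpha-\alpha|\le3\beta^{1/4}$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
\emph{The protocol.} Fix positive weights $(w_y)_{y\in\sY}$, to be chosen below. Bob draws a uniform bit $B$ and an array $K=(K_{y,b})$, indexed by $\sY\times\{0,1\}$, of independent Poisson variables with means $1/(2w_y)$. He adds one to the entry $(Y,B)$ and sends the resulting array $K^+$. For an array $n$, put
\[
Z_b(x,n)=\sum_yW_x(y)\,w_y\,n_{y,b},\qquad Z=Z_0+Z_1.
\]
Alice outputs $A=b$ with probability $Z_b(X,K^+)/Z(X,K^+)$.

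Lowering the entry $(y,b)$ of $n$ by one multiplies $\Pr[K=n]$ by $2w_yn_{y,b}$. Therefore
\begin{equation}\label{eq:plant}
\Pr[K^+=n,\,B=b\mid X=x]=\Pr[K=n]\,Z_b(x,n).
\end{equation}
So Alice draws $A$ from her posterior for $B$. If this posterior is $(p,1-p)$, then $\theta\in\{p,1-p\}$ and $\Pr[A\ne B]=\E[2p(1-p)]$. Thus property~2 follows from property~1. Summing~\eqref{eq:plant} also gives
\begin{equation}\label{eq:small}
\Pr[Z(X,K^+)<z]\le z\qquad(z>0).
\end{equation}

\emph{The weights.} Let $\alpha_y(w)=\Pr[A\ne B\mid Y=y]$, a continuous function of $w$. Put $S=Z(X,K)$. The law of $K$ is unchanged when $b=0$ and $b=1$ are exchanged, so
\[
\alpha_y(w)=\frac12\,\E\left[\frac{S}{S+W_X(y)w_y}\,\middle|\,Y=y\right].
\]
We have $\E[S|X,Y]=1$. Also $S\ge W_X(y)w_yK_y$, where $K_y=K_{y,0}+K_{y,1}$ is Poisson with mean $1/w_y$. Hence
\[
\frac12\,\E\frac{K_y}{K_y+1}\;\le\;\alpha_y(w)\;\le\;\frac{\E[1/W_X(y)\mid Y=y]}{2w_y}.
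\]
Both bounds depend only on $w_y$. The lower one tends to $\frac12$ as $w_y\to0$, and the upper one tends to $0$ as $w_y\to\infty$.

Consequently, on a suitable box $[w_-,w_+]^{\sY}$, each function $\alpha_y-\alpha$ is positive on the face $w_y=w_-$ and negative on the face $w_y=w_+$. The Poincar\'e--Miranda theorem~\cite{Kulpa97} states that continuous functions with these signs have a common zero in the box. Fix such a point $w$. Then
\begin{equation}\label{eq:equal}
\Pr[A\ne B\mid Y=y]=\alpha\quad\text{for every }y,
\end{equation}
which gives property~1.

\emph{Bob's information.} Bob's view is $(Y,B,K)$. Put $\phi(x)=Z_{1-B}(x,K^+)/Z(x,K^+)$, so that $\hat\alpha=\E[\phi(X)\mid Y,B,K]$. Introduce $X'$, with $(X,X',Y)$ independent of $(B,K)$. Then $\E\hat\alpha^2=\E[\phi(X)\phi(X')]$.

Given $(X,X',Y,B)$, the means of $\phi(X)$ and $\phi(X')$ are $g(X,Y)$ and $g(X',Y)$ for a single function $g$. By~\eqref{eq:equal}, $\E[g(X,Y)|Y]=\alpha$, and so $\E[g(X,Y)g(X',Y)]=\alpha^2$. It follows that
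\begin{equation}\label{eq:var}
\E(\hat\alpha-\alpha)^2=\E\,\mathrm{Cov}\big(\phi(X),\phi(X')\mid X,X',Y,B\big).
\end{equation}

Let $D=\{y:W_X(y)\ge W_{X'}(y)\}$. Let $\tilde\phi$ be the value of $\phi(X)$ when the entries of $K$ with $y\notin D$ are set to zero. Let $\tilde\phi'$ be the value of $\phi(X')$ when those with $y\in D$ are set to zero. The added point $(Y,B)$ is kept in both cases. These two variables use disjoint parts of $K$, so their conditional covariance is zero.

Let $r$ be the resulting decrease in $Z(X,K^+)$. Then
\[
\E r\le\E\sum_y\min\{W_X(y),W_{X'}(y)\}\le\beta,
\qquad
|\phi(X)-\tilde\phi|\le\frac{r}{Z(X,K^+)}\le1.
\]
Applying~\eqref{eq:small} with $z=\sqrt\beta$ gives $\E|\phi(X)-\tilde\phi|\le2\sqrt\beta$. The same argument gives $\E|\phi(X')-\tilde\phi'|\le2\sqrt\beta$.

All four variables lie in $[0,1]$. Replacing one of them changes a covariance by at most twice the mean absolute change. So~\eqref{eq:var} is at most $8\sqrt\beta$, and property~3 follows.
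\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:samples}}

Alice may know more about the noise in Lemma~\ref{lem:bsc} than the receiver of a true binary symmetric channel would. When $\alpha$ is small, the pairing method of Cr\'epeau and Kilian~\cite{CK88}, followed by XOR amplification as in~\cite{DKS99}, tolerates this.

Let $\alpha$ be a small constant and $L=\lceil\alpha^{-3/2}\rceil$. Choose $J$ so that $J$ independent bits with mean $2\alpha(1-\alpha)$ contain at least $L$ zeros and $L$ ones, except with probability at most $\alpha$. Choose $\beta_0>0$ with $6J\beta_0^{1/4}\le\alpha$. By~\eqref{eq:tensor}, $1-\eta(P^n)\le\beta_0$ for $n=\lceil\ln(1/\beta_0)/\eta(P)\rceil$.

The parties run Lemma~\ref{lem:bsc} independently $2J$ times on $P^n$. They obtain bits $(A_j,B_j)$ and $(A_j',B_j')$ for $j=1,\dots,J$, and continue as follows.
\begin{enumerate}
\item Bob sends each $B_j\oplus B_j'$. Alice computes $e_j=A_j\oplus A_j'\oplus B_j\oplus B_j'$.
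\item Alice draws a uniform bit $u$. She picks uniform $L$-subsets $I_u\subseteq\{j:e_j=0\}$ and $I_{1-u}\subseteq\{j:e_j=1\}$. If this is impossible, she picks a uniform pair of disjoint $L$-sets instead. She sends $(I_0,I_1)$.
\item Alice outputs $u$ and $s=\bigoplus_{j\in I_u}A_j$. Bob outputs $v=\bigoplus_{j\in I_0\cup I_1}B_j$ and $t=\bigoplus_{j\in I_0}B_j$.
\end{enumerate}

\emph{Correctness.} We have $t\oplus uv=\bigoplus_{j\in I_u}B_j$. Also
\[
\Pr[A_j\ne B_j\mid e_j=0]=\frac{\alpha^2}{\alpha^2+(1-\alpha)^2}\le2\alpha^2.
\]
So $\Pr[s\oplus t\ne uv]\le\alpha+2L\alpha^2$.

\emph{Security against Bob.} Suppose the $2J$ noise bits were independent of his views in the $2J$ runs. By symmetry, $(I_u,I_{1-u})$ would be a uniform pair of disjoint sets, so his whole view would be independent of $u$. By property~3, the actual law is within $6J\beta_0^{1/4}\le\alpha$ of this one. The mean absolute bias of $u$ is therefore at most $2\alpha$.

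\emph{Security against Alice.} Given her view, the bits $B_j$ are independent. Let $\gamma_j$ be the bias of $B_j$. Let $\theta,\theta'$ be her posterior error probabilities in the two runs of pair $j$, before Step~1, and put $\Delta=\theta(1-\theta')+\theta'(1-\theta)$. Given her views in these runs, $e_j=1$ has probability $\Delta$, and in that case
\[
1-\gamma_j^2=\frac{4\theta(1-\theta)\theta'(1-\theta')}{\Delta^2}.
\]
Since $\Delta\le1$ and $\E\Delta\le2\alpha$, property~2 gives
\[
\E[1-\gamma_j^2\mid e_j=1]\ge\frac{4(\alpha/2)^2}{2\alpha}=\frac\alpha2.
\]
The sets depend only on $(e_j)$ and Alice's fresh coins, and the $\gamma_j$ are independent given $(e_j)$. Biases multiply under XOR. So the mean absolute bias of $v$ is at most $\alpha+(1-\alpha/2)^{L/2}$.

All three bounds tend to zero with $\alpha$. By~\eqref{eq:bias}, a suitable absolute constant $\alpha$ gives an $\epsilon_0$-faulty batch of size one from $O(1/\eta)$ samples. Lemma~\ref{lem:combine} then gives the claim about $m$ OTs. Together with~\eqref{eq:converse} and Lemma~\ref{lem:round}, we obtain
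\[
\frac1{3200\,\delta}\le N(P)\le O(1/\eta)\le O(1/\delta),
\]
which completes the proof.\hfill$\blacksquare$

\subsection{Functionalities with Inputs}

A finite two-party functionality $F$ takes an input from each party and returns a randomized output to each. Calling $F$ on independent random inputs produces a set up, in which each party holds its input and its output. Let $\delta(F)$ be the supremum of $\delta$ over these set ups. The next result makes the semi-honest completeness theorems of~\cite{Kilian00,MPR12} quantitative.

\begin{corollary}
If $\delta(F)>0$, then $O((m+\log(1/\epsilon))/\delta(F))$ calls to $F$ suffice to $\epsilon$-securely sample $m$ OTs. To $\frac1{40}$-securely sample one OT, $\Omega(1/\sqrt{\delta(F)})$ calls are necessary.
\end{corollary}
\begin{IEEEproof}
The first claim follows from Theorem~\ref{thm:samples}. For the second, we show by induction that after $n$ calls the views are within $n\sqrt{2\delta(F)}$ of a resolvable law, in the metric $\|\sqrt P-\sqrt T\|$.

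Apply the next messages and the next call to both the actual law and its resolvable approximation. This does not increase their distance. In the approximation, the views just before the call are independent given $Q$, and hence so are the inputs. Given $Q$, the views after the call can therefore be generated in two stages. First draw one of the set ups defining $\delta(F)$. Then let each party locally append its earlier view, sampled conditionally on its input.

For each value of $Q$, replace this set up by the nearest resolvable law. The resulting views are resolvable, and have moved by at most $\sqrt{2\delta(F)}$. This completes the induction, and Lemma~\ref{lem:imposs} applies.
\end{IEEEproof}

Thus a sequence of functionalities $F_n$, on domains of any size, gives OT with negligible error from $\mathrm{poly}(n)$ calls if and only if $\delta(F_n)\ge1/\mathrm{poly}(n)$ for all large $n$.

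\section{Lowerbounds on the Rate of Two-Party Secure Sampling}\label{sec:rate}

Tension can be much larger than $\delta$, even when both parties hold bits, because a rare pair may carry many bits of information. We now show that such pairs also yield many OTs.

\begin{theorem}\label{thm:rate}
For every set up $P$ with $k=\min\{|\sX|,|\sY|\}\ge2$,
\begin{equation}\label{eq:rate}
\tau(P)=O\big(R(P)+\delta(P)\log k\big).
\end{equation}
Consequently, $\Omega(\tau(P)/\log k)\le R(P)\le O(\tau(P))$.
\end{theorem}

The consequence follows from~\eqref{eq:rate}, Theorem~\ref{thm:samples} and~\eqref{eq:PP}.

\paragraph*{Remark} Fix a target $(U,V)$ that is not resolvable and can be sampled from OTs at some rate $r_0>0$. Any non-resolvable target with dyadic probabilities qualifies~\cite{GMW87}. Its rate from $P$ lies between $r_0R(P)$ and $\tau(P)/\tau(p_{UV})$. So the tension bound is again tight within $O(\log k)$, with a constant depending only on the target.

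\subsection{Two Binary Set Ups}

\begin{lemma}\label{lem:binary}
There is a constant $M_0$ for which the following holds. Suppose each sample is either publicly discarded, or leaves Alice with a row and Bob with a column of the matrix
\[
p\begin{pmatrix}1&\rho\\ \sigma&\omega\end{pmatrix},
\]
whose entries are the probabilities of these four outcomes. Suppose $M=2^\ell\ge M_0$, with $\ell$ an integer, satisfies one of
\begin{align*}
\mathrm{(I)}\quad&\rho\ge M^2,\quad\sigma\ge M^2,\quad\rho\sigma\ge M^5\omega;\\
\mathrm{(II)}\quad&\rho\ge M,\quad\omega\ge M\rho,\quad\omega\ge M^2\rho\sigma;\\
\mathrm{(III)}\quad&\sigma\ge M,\quad\omega\ge M\sigma,\quad\omega\ge M^2\rho\sigma.
\end{align*}
Then $n$ samples yield $\Omega(p\ell n)$ OTs, with error tending to zero as $n\to\infty$.
\end{lemma}
\begin{IEEEproof}
Case (III) is case (II) with the parties exchanged. In the other two cases we produce independent batches of size $\ell$ at rate $\Omega(p)$, whose failure probabilities tend to zero as $M\to\infty$, uniformly in the other parameters. The law of large numbers and Lemma~\ref{lem:combine} then finish the proof. Note that a party can multiply a row or column by any factor in $[0,1]$, by publicly discarding the corresponding samples at random.

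\emph{Case (I).} Multiply the second row by $M^2/\sigma$ and the second column by $M^2/\rho$. Name the rows $0,1$ and the columns $1,0$. The pairs $(0,0)$ and $(1,1)$ now have weight $M^2$, the pair $(0,1)$ has weight 1, and the pair $(1,0)$ has weight at most $1/M$.

Divide the retained samples into blocks of $M^2$. Divide each block into $M$ groups of size $M$, indexed by $\{0,1\}^\ell$. The parties announce their Hamming weights on each block, and accept it if Bob's exceeds Alice's by exactly one.

Let $\mathcal E$ be the event that a block contains exactly one $(0,1)$ and no $(1,0)$. It has probability $\Omega(1)$ and implies acceptance. Acceptance without $\mathcal E$ requires a pair $(1,0)$, which has probability $O(1/M)$. So accepted blocks occur at rate $\Omega(p)$, and they satisfy $\mathcal E$ with probability $1-O(1/M)$.

On $\mathcal E$, let $z\in\{0,1\}^\ell$ index the group containing the disagreement. The parties hold additive shares of a unit vector, so they can compute shares of functions of $z$, as with distributed point functions~\cite{GI14}. For $h=1,\dots,\ell$, let $n_h$ and $n'_h$ count Alice's and Bob's ones in the groups whose index has $h$-th bit 1. Define the output bits by
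\[
-n_h\equiv u_h+2s_h,\qquad n'_h\equiv v_h+2t_h\pmod4.
\]
On $\mathcal E$ we have $n_h'-n_h=z_h\in\{0,1\}$. Since $u_h+v_h=(u_h\oplus v_h)+2u_hv_h$, this gives $u\oplus v=z$ and $s\oplus t=u\wedge v$.

Given $\mathcal E$ and Alice's view, the disagreement is uniform among her zeros. By Hoeffding's inequality, with probability $1-o(1)$ every group contains $(\frac12\pm M^{-1/3})M$ of her zeros. In that case each value of $z$, and hence of $v$, has probability at least $(1-o(1))2^{-\ell}$. The same argument applies to Bob and his ones.

\emph{Case (II).} Multiply the second row by $M\rho/\omega$ and the second column by $M/\rho$. Name both the rows and the columns $1,0$. The pairs $(1,1)$, $(1,0)$ and $(0,0)$ now have weights $1$, $M$ and $M^2$, and the pair $(0,1)$ has weight at most $1/M$.

Divide the retained samples into runs of length $M$. Alice announces the runs in which she has exactly one 1. Each run qualifies with probability $\Omega(1)$. Collect the qualifying runs into blocks of $M$ runs, indexed by $\{0,1\}^\ell$. Bob accepts a block if he has exactly one 1 in it.

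Let $\mathcal E$ be the event that the block contains exactly one $(1,1)$ and no $(0,1)$. Again $\mathcal E$ has probability $\Omega(1)$, acceptance without $\mathcal E$ has probability $O(1/M)$, and accepted blocks occur at rate $\Omega(p)$.

Let $K_z\in\{0,1\}^\ell$ be the position of Alice's 1 in run $z$, and let $v$ index the run containing Bob's 1. Given $\mathcal E$, the variables $v$ and $(K_z)$ are independent and uniform. Alice's data are exactly $(K_z)$, and Bob's are exactly $(v,K_v)$. Alice draws uniform $u,s\in\{0,1\}^\ell$ and sends $K_z\oplus s\oplus(u\wedge z)$ for every $z$. Bob recovers $t=s\oplus(u\wedge v)$. On $\mathcal E$, Alice learns nothing about $v$ and Bob learns nothing about $u$.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:rate}}

We may assume that $k=|\sX|$ and $\delta=\delta(P)>0$. Let $T$ attain $\delta$, and write it as in~\eqref{eq:blocks} with all $\pi_i>0$. Extend the supports of the $\mu_i$ and $\nu_i$ to partitions $\{\sX_i\}$ and $\{\sY_i\}$. There are at most $k$ indices $i$. Fix $x_i$ with $\mu_i(x_i)\ge1/k$.

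Call $(x,y)$ \emph{ordinary} if $0<T(x,y)/4\le P(x,y)\le4T(x,y)$, and \emph{exceptional} otherwise. On an exceptional pair, $\max\{P,T\}\le4(\sqrt P-\sqrt T)^2$. Let $\delta_y$ be the sum of $\max\{P,T\}$ over the exceptional pairs in column $y$. Then $\sum_y\delta_y\le8\delta$.

Write $P^\circ$ for the restriction of $P$ to ordinary pairs. For any set $S$ of pairs,
\begin{equation}\label{eq:compare}
\tfrac14(T(S)-8\delta)\le P^\circ(S)\le P(S)\le4T(S)+8\delta.
\end{equation}
If $S$ lies in column $y$, we may replace $8\delta$ by $\delta_y$.

\emph{Step 1: The auxiliary variable.} We define $Q$ as a function of $(X,Y)$. An ordinary pair in $\sX_i\times\sY_i$ gets the label $i$. Now consider an exceptional pair $(x,y)\in\sX_i\times\sY_j$ of mass $m=P(x,y)>0$. Put
\[
a=\log^+\frac{T(x)}\delta,\qquad b=\log^+\frac{T(y)}{\delta_y},\qquad
A=\log^+\frac{\pi_i}\delta,\qquad B=\log^+\frac{\pi_j}\delta.
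\]
The pair receives the cheapest of the following labels, where $*x$ is a new label reserved for row $x$.
\[
\begin{array}{l|cccc}
\text{label}&*x&i\ (\text{if }i\ne j)&j\ (\text{if }i\ne j)&i\ (\text{if }i=j)\\\hline
\text{price}&a+b&A-a+b&a+B-b&A-a-b
\end{array}
\]
Define the \emph{depth} of the pair as
\[
\lambda=\begin{cases}
\max\{\min(a,b),\ \min(a,A-a),\ \min(b,B-b)\},&i\ne j,\\
\max\{0,\ \min(\max(a,b),\,A-a-b)\},&i=j.
\end{cases}
\]
The cheapest price is at most $2\lambda$. Indeed, for $i\ne j$ it is at most $b+\min(a,A-a)$, which suffices if $a\ge b$, and at most $a+\min(b,B-b)$, which suffices if $b\ge a$. For $i=j$, use $a+b\le2\max(a,b)$.

Let $m'$ be the total mass of the exceptional pairs in row $x$ that have the same label as $(x,y)$. Define the \emph{slack} of the pair as
\[
\kappa=\log k+\log\frac{8\delta}{m'}+\log\frac{\delta_y}m\ \ge1.
\]
If $n$ positive numbers $z_h$ have sum at most $D$, then $\sum_hz_h\log(D/z_h)\le D(1+\log n)$. There are at most $k(k+1)$ combinations of a row and a label used in it, and each column has $k$ pairs. Summing over exceptional pairs therefore gives
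\begin{equation}\label{eq:slack}
\sum m\kappa=O(\delta\log k).
\end{equation}

\emph{Step 2: The tension of $Q$.} Since $Q$ is a function of $(X,Y)$, we have $\tau(P)\le\E\,c(X,Y)$, where
\begin{equation}\label{eq:cost}
c(x,y)=\log\frac{P(x)P(q)}{P(x,q)^2}+\log\frac{P(y)P(x,y)}{P(y,q)^2}
\end{equation}
and $q$ is the label of $(x,y)$.

We first treat ordinary pairs. Put $P^\circ(i)=P^\circ(\sX_i\times\sY_i)$. When $P^\circ(i)>0$, let $T^\circ(x,y)=P^\circ(x)P^\circ(y)/P^\circ(i)$ on $\sX_i\times\sY_i$, and let $T^\circ=0$ elsewhere. An ordinary pair with label $i$ has $P(x,q)\ge P^\circ(x)$ and $P(y,q)\ge P^\circ(y)$. So
\[
c(x,y)\le\log\frac{P(x)}{P^\circ(x)}+\log\frac{P(y)}{P^\circ(y)}
+\log\frac{\Pr[Q=i]}{P^\circ(i)}+\log\frac{P^\circ(x,y)}{T^\circ(x,y)}.
\]
Sum this with weights $P^\circ$. Each of the first three terms contributes $O(\delta)$, because $z\ln(z'/z)\le z'-z$.

For the last term, note that $P^\circ$ and $T^\circ$ have the same marginals. On the support of $T^\circ$, the function $\ln(T^\circ/T)$ is a function of $x$ plus a function of $y$. Hence $\sum P^\circ\ln(T^\circ/T)=\sum T^\circ\ln(T^\circ/T)\ge\sum(P^\circ-T)$, and so
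\[
\sum P^\circ\ln\frac{P^\circ}{T^\circ}\le\sum\Big(P^\circ\ln\frac{P^\circ}T-P^\circ+T\Big).
\]
On the right, an ordinary pair contributes $O((\sqrt P-\sqrt T)^2)$ and an exceptional pair contributes $T$. Thus the ordinary pairs contribute $O(\delta)$ to $\E\,c$.

Now take an exceptional pair. By~\eqref{eq:compare} and the definition of $\kappa$,
\[
P(x)\le12\delta2^a,\quad P(x,q)\ge\delta2^{-\kappa},\quad
P(y)\le5\delta_y2^b,\quad P(y,q)\ge m\ge\delta_y2^{-\kappa}.
\]
Also $m\le\delta_y$. Since exceptional pairs have total mass at most $8\delta$, we have $\Pr[Q=i]\le12\delta2^A$ and $\Pr[Q=j]\le12\delta2^B$. For $q=*x$ we have $P(q)=P(x,q)$. Finally,~\eqref{eq:compare} gives the stronger bounds
\begin{align*}
P(x,q)&\ge\max\{m',P^\circ(x)\}\ge\delta\,2^{a-O(\kappa)}&&\text{if }q=i,\\
P(y,q)&\ge\max\{m,P^\circ(y)\}\ge\delta_y2^{b-O(\kappa)}&&\text{if }q=j.
\end{align*}
Up to $O(\kappa)$, the first term of~\eqref{eq:cost} is therefore at most $a$ for $q=*x$, at most $A-a$ for $q=i$, and at most $a+B$ for $q=j\ne i$. The second term is at most $-b$ for $q=j$, and at most $b$ otherwise. These add up to the prices in Step~1, so $c(x,y)\le2\lambda+O(\kappa)$.

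Call the pair \emph{deep} if $\lambda\ge C\kappa$, for a large absolute constant $C$. By~\eqref{eq:slack},
\begin{equation}\label{eq:deep}
\tau(P)\le2\sum_{\text{deep}}m\lambda+O(\delta\log k).
\end{equation}

\emph{Step 3: A protocol for the deep pairs.} It remains to show that $R(P)=\Omega(\sum_{\text{deep}}m\lambda)$. To each deep pair $(x,y)$, attach a symbol $x'$ and an index $h$ using one applicable line of the following table. The remaining columns are verified below.
\[
\begin{array}{l|cc|ccc|c}
&x'&h&\log\rho&\log\sigma&\log\omega&\text{case}\\\hline
i\ne j,\ \lambda=\min(a,b)&x_j&i&a&b&\le0&\mathrm{(I)}\\
i\ne j,\ \lambda=\min(a,A-a)&x_i&i&a&\le0&A&\mathrm{(II)}\\
i\ne j,\ \lambda=\min(b,B-b)&x_j&j&\le0&b&B&\mathrm{(III)}\\
i=j,\ a\ge b&x_i&i&a&\le b&A&\mathrm{(II)}\\
i=j,\ a<b&x_i&i&\le a&b&A&\mathrm{(III)}
\end{array}
\]
In every line $x'\ne x$. This is clear in the first and third lines. In the others $A-a\ge\lambda>\log k$, whereas $x=x_i$ would imply $A-a\le\log k$.

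The parties treat each sample independently, as follows.
\begin{enumerate}
\item Alice announces a symbol $x$. With probability $\frac12$ it is $X$, and otherwise it is uniform on $\sX$.
\item Bob tosses a private fair coin. On heads he announces $y=Y$. On tails he announces each $y$ with probability $\delta_y/(8\delta)$, and discards the sample with the remaining probability.
\item They discard the sample if $(x,y)$ is not deep. Otherwise $x'$ and $h$ are now public, and Alice discards the sample unless $X\in\{x,x'\}$.
\item Bob announces a symbol $y'$. On heads it is drawn from $\nu_h$. On tails it is $Y$.
\end{enumerate}

Fix the announcements $(x,y,y')$, with $\nu_h(y')>0$. Apart from local randomness, what remains private is Alice's symbol, $x$ or $x'$, and Bob's coin, heads or tails. Put $\xi(\tilde x)=P(\tilde x,y')/\nu_h(y')$. The four outcomes have probabilities as in Lemma~\ref{lem:binary}, with
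\[
p\ge\frac{m\,\nu_h(y')}4,\qquad
\rho=\frac{\delta_y}m\cdot\frac{\xi(x)}{8\delta},\qquad
\sigma=\frac{P(x',y)}{(k+1)m},\qquad
\omega=\frac{\delta_y}m\cdot\frac{\xi(x')}{8\delta(k+1)}.
\]

Let $y'\sim\nu_h$ and $\tilde x\in\{x,x'\}$. By Markov's inequality and~\eqref{eq:compare}, with probability at least $\frac78$,
\[
\xi(\tilde x)\le32\,T(\{\tilde x\}\times\sY_h)+64\delta.
\]
Here $T(\{\tilde x\}\times\sY_h)$ equals $T(\tilde x)$ if $\tilde x\in\sX_h$, and is zero otherwise. If $\tilde x\in\sX_h$ and $T(\tilde x)\ge64\delta$, then $(\tilde x,y')$ is ordinary with probability at least $\frac78$, and in that case $\xi(\tilde x)\ge T(\tilde x)/4$. Call $y'$ \emph{typical} if all applicable bounds hold. There are at most four, so typical symbols have $\nu_h$-probability at least $\frac12$.

For typical $y'$, the table gives $\log\rho$, $\log\sigma$ and $\log\omega$ up to an additive $O(\kappa)$, with a constant that does not depend on $C$. For $\rho$ and $\omega$, use the bounds on $\xi$, together with $\pi_h/k\le T(x_h)\le\pi_h$ and $1\le\delta_y/m\le2^\kappa$. For $\sigma$, apply~\eqref{eq:compare} in column $y$, noting that $T(y)/k\le T(x_j,y)\le T(y)$ and that $T(x_i,y)=0$ if $i\ne j$. The lower bounds apply because every entry shown without ``$\le$'' is at least $\lambda\ge C\kappa$.

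For large enough $C$, it follows that the indicated case of Lemma~\ref{lem:binary} holds with $\ell=\lfloor\lambda/4\rfloor$. Different announcements correspond to disjoint sets of samples, so their rates add. Summing over typical $y'$ and over deep pairs gives $R(P)=\Omega(\sum_{\text{deep}}m\lambda)$. With~\eqref{eq:deep}, this proves~\eqref{eq:rate}.\hfill$\blacksquare$

\subsection{The Rate of Bit-OT from a Binary Symmetric Source}

\begin{corollary}
For the binary symmetric source with crossover probability $0<p<\frac12$,
\[
R=\Theta\big(\min\{H_2(p),\,1-H_2(p)\}\big).
\]
\end{corollary}
\begin{IEEEproof}
For the upperbound, use~\eqref{eq:PP} with $Q=Y$ and with $Q$ constant. For $p$ below a small constant, apply case (I) of Lemma~\ref{lem:binary} with corner probability $p/2$, $\rho=\sigma=(1-p)/p$, $\omega=1$ and $\ell=\lfloor\frac13\log\rho\rfloor$. This gives $R=\Omega(p\log(1/p))$. For the remaining $p$, Example~\ref{eg:bss} gives $\eta=\Theta((1-2p)^2)=\Theta(1-H_2(p))$, and Theorem~\ref{thm:samples} applies.
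\end{IEEEproof}

At low noise, the first OT therefore costs $\Theta(1/p)$ samples, while the amortized cost is only $\Theta(1/(p\log(1/p)))$. So Theorems~\ref{thm:samples} and~\ref{thm:rate} do require two different measures.

\section{Conclusion}

Tension was introduced to show what two parties cannot do with a set up. We have shown that it also describes what they can do. Its Hellinger counterpart determines the cost of one OT for every set up, within an absolute constant. Tension itself determines the amortized cost, within a factor logarithmic in the smaller alphabet.

The main question left open is whether $R(P)=\Theta(\tau(P))$ for all set ups. A natural test case is a uniform edge of a random bipartite graph with $k$ vertices on each side and degree about $\sqrt k$. It also remains to close the quadratic gap for functionalities with inputs, and to find bounds that are independent of the alphabets when the parties may be malicious.

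\appendices
\section{Details Omitted from Section~\ref{sec:samples}}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:combine}]
We use algebraic geometric secret sharing~\cite{CC06} over $\F=\F_{2^{10}}$. The Garcia--Stichtenoth tower~\cite{GS95} provides, for every $g_0\ge1$, a curve over $\F$ of genus $g$, with $g_0\le g=O(g_0)$, that has more than $12g$ rational points. Take $g_0$ to be a large multiple of $m+\log(1/\epsilon)$.

Choose $g$ \emph{output points}, $11g$ \emph{working points}, and one further point. Let $\mathcal L_d$ be the space of functions whose only pole is at the last point and has order at most $d$. By the Riemann--Roch theorem, a uniform element of $\mathcal L_{4g}$ takes independent uniform values at any $2g$ of the other points. A nonzero element of $\mathcal L_{8g}$ has at most $8g$ zeros. So an element of $\mathcal L_{8g}$ can be recovered from its values at the working points in spite of $g$ errors.

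\emph{The protocol.} An OT converts a bit $a$ held by Alice and a bit $x$ held by Bob into XOR shares of $ax$~\cite{Beaver95}. They announce $a\oplus u$ and $x\oplus v$, and their shares are $a(x\oplus v)\oplus s$ and $(a\oplus u)v\oplus t$. By expanding in a basis, 100 OTs give additive shares of a product in $\F$.

Assign 100 batches to each working point. The following is run $\ell$ times in parallel, with fresh randomness, each run using a different coordinate of the batches.

Alice draws uniform $f\in\mathcal L_{4g}$ and $r\in\mathcal L_{8g}$. Bob draws a uniform $f'\in\mathcal L_{4g}$. At each working point they compute shares of the value of $ff'$, and Alice sends her share plus the value of $r$. Bob adds his own shares and decodes $z=ff'+r\in\mathcal L_{8g}$.

Fix an $\F_2$-linear projection $\Pi:\F\to\F_2$. At each output point, write the values of $f$ and $f'$ as $u+\bar u$ and $v+\bar v$, where $u,v\in\F_2$ and $\bar u,\bar v\in\ker\Pi$. The parties announce $\bar u$ and $\bar v$. Alice outputs $u$ and $s=\Pi(r+f\bar v)$. Bob outputs $v$ and $t=\Pi(z+\bar uv)$. If decoding succeeds, then $s\oplus t=uv$.

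\emph{Security.} Fix one party as the curious one. Call a working point \emph{bad} if that party's event fails in one of its 100 batches. Points are bad independently, each with probability at most $1/22$. So more than $g$ are bad with probability $2^{-\Omega(g)}\le\epsilon$.

Condition on a set of at most $g$ bad points. Decoding then succeeds. The functions $f,f',r$ are independent of this conditioning, so the outputs are exactly independent OTs. At each bad point, give the curious party the entire batches and the other party's inputs. At every other point, the other party's input bits are masked by bits that are independent and uniform, also across the $\ell$ runs.

Before the last announcements, a curious Alice thus learns only the values of $f'$ at the bad points. A curious Bob learns only $z$ and the values of $f$ at the bad points, since these determine the values of $r$ there. Moreover, $z$ is uniform and independent of $(f,f')$.

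There are at most $2g$ bad points and output points together. Hence the other party's function is still uniform at the output points. After the last announcements, that party's first output bits remain uniform given the curious party's view. So, under the conditioning, the Markov chain required for security holds exactly. Removing the conditioning costs at most $\epsilon$. The protocol produces $\ell g\ge\ell m$ OTs from $1100g$ batches.
\end{IEEEproof}

\end{document}
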